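\documentclass[10pt,reqno,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathcal N}
\newcommand{\UU}{\mathcal U}
\newcommand{\XX}{\mathcal X}
\newcommand{\co}{\mathrm{co}}
\newcommand{\ep}{\epsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\nn}[1]{\Vert #1\Vert}

\begin{document}

\title{Generalized SQG equations on the half-plane in Sobolev conormal spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local well-posedness of the generalized surface quasi-geostrophic equation on the half-plane for every $\alpha\in(0,1/2)$, which is the whole range between the Euler and SQG equations. The class of data contains all compactly supported functions that are smooth up to the boundary, and the data need not vanish there. For each such $\alpha$, we also show that some of these solutions break down in finite time. Results of this kind were previously known for $\alpha\le1/4$. The loss of derivatives that occurs for $\alpha>1/4$ is offset by the shear that the solution generates along the boundary.
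\end{abstract}

\maketitle

\section{Introduction}

We study local well-posedness and singularity formation for the generalized surface quasi-geostrophic equation
\begin{equation}\label{gsqg}
 \theta_t+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-1+\alpha}\theta
 \qquad\text{in }\Omega\times(0,T),
\end{equation}
where $\Omega=\{(x,z)\in\RR^2:z>0\}$, $\Delta$ is the Dirichlet Laplacian, and $0<\alpha<1/2$. The velocity is tangent to the boundary, and no condition is placed on $\theta$ there. The endpoints $\alpha=0$ and $\alpha=1/2$ correspond to the Euler and SQG equations.

In the absence of a boundary, the local theory is classical; see \cite{CMT,CCCGW}. Constantin and Nguyen, in~\cite{CN}, constructed strong solutions of SQG in bounded domains that vanish on the boundary. Solutions that do not vanish on the boundary are of special interest, since they come with a robust mechanism for blow-up. Kiselev, Ryzhik, Yao, and Zlato\v s found this mechanism in~\cite{KRYZ}, for patches touching the boundary and small~$\alpha$, using the local theory from~\cite{KYZ}. The range was later enlarged by Gancedo and Patel in~\cite{GP} and by Zlato\v s in~\cite{Z}; see also~\cite{MTXX}.

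For continuous solutions with a nonzero trace, the known theory stops at $\alpha=1/4$. Jeong, Kim, and Yao, in~\cite{JKY}, and Zlato\v s, in~\cite{Z}, proved local well-posedness for $\alpha\le1/4$ in anisotropic spaces where $\p_x\theta$ is bounded while $\p_z\theta$ may grow like a negative power of~$z$. In the same range, \cite{Z} provides solutions that blow up in finite time. Both papers also contain negative results. By~\cite{JKY}, smooth data may have no solution in H\"older spaces above a certain exponent. By~\cite{Z}, the equation with $\alpha>1/4$ is ill-posed in each of the weighted Lipschitz spaces used there. For $1/4<\alpha<1/2$, it has therefore remained open, as far as we know, whether smooth data with a nonzero trace have a unique regular local solution, and whether such solutions can break down. Blow-up for a one-dimensional reduction with infinite energy is studied in~\cite{HQSW}. Theorems~\ref{T1} and~\ref{T2} below answer both questions affirmatively for all $\alpha<1/2$.

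We first explain the obstruction. Let $\beta=2\alpha$. The odd extension of $\theta$ jumps across the boundary, which creates the shear
\begin{equation}\label{shear0}
 \p_zu_1\sim\theta z^{-\beta}\qquad\text{as }z\to0 .
\end{equation}
As a result, $\p_z\theta$ is in general of size $z^{-\beta}$ at positive times. The linearization of \eqref{gsqg} contains the term
\begin{equation}\label{bad}
 \p_z\theta\,\p_x(-\Delta)^{-1+\alpha}f ,
\end{equation}
which near the boundary acts on $f$ as an operator of order $2\beta-1$. This order is positive exactly when $\alpha>1/4$.

Our starting point is the method of Ayd{\i}n and Kukavica from~\cite{AK}, who solved the Euler equations in Sobolev conormal spaces with a normal derivative that is merely bounded; see \cite{Gu,MR} for earlier uses of these spaces. They write the transport operator in terms of conormal derivatives. Two bounded conormal derivatives then control every commutator, except the one in which all derivatives fall on the normal velocity. That term contains an undifferentiated normal derivative of the solution, which is estimated pointwise along trajectories. In this way, no high-order bound on the normal derivative is ever needed. We use the same division of the estimates. For \eqref{gsqg}, it reduces the problem to the single term \eqref{bad} and to a pointwise bound on $\p_z\theta$.

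The difference from \cite{AK} is that this bound cannot be uniform. What we propagate is
\begin{equation}\label{struct0}
 |\p_z\theta|+|z\p_z^2\theta|\lec1+|\theta|z^{-\beta}.
\end{equation}
By \eqref{shear0}, this says that $\p_z\theta$ is large only where the shear is equally large. A strong shear quickly moves a wave to high normal frequencies, where the operator in \eqref{bad} is weak. Thus, although \eqref{bad} is unbounded at each time, its effect over a time interval is bounded. The mechanism is the one behind inviscid damping, and our integration by parts is related to the vector field method in~\cite{WZZ}. To use it, we treat \eqref{bad} as a smooth perturbation in the sense of Kato~\cite{K} and apply the Christ--Kiselev lemma~\cite{CK}, a combination familiar from dispersive equations; see~\cite{RS}.

For the blow-up, we use the odd symmetry and the moving barrier from~\cite{KRYZ,Z}. Those papers bound the velocity on the barrier by considering the worst possible $\theta$ outside it, which restricts~$\alpha$. We show instead that a moment of $1-\theta$ remains small in self-similar variables. The velocity then stays close to that of the state $\theta=\operatorname{sgn}x$, the analog of the Bahouri--Chemin solution~\cite{BC}, and the barrier persists for every $\alpha<1/2$. The symmetrization behind the moment bound is of the type used by Iftimie, Sideris, and Gamblin in~\cite{ISG}.

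In Section~\ref{sec2}, we state the theorems, two preliminary lemmas, and the a~priori estimates. Section~\ref{sec3} establishes these estimates. The local solution is constructed in Section~\ref{sec4}, and its breakdown is shown in Section~\ref{sec5}.

\section{Preliminaries and the Main Results}\label{sec2}

Throughout, $\beta=2\alpha\in(0,1)$. We write $X=(x,z)$, $Y=(x',z')$, and $\bar Y=(x',-z')$. We set $\Omega_R=[-R,R]\times(0,R]$ for $R\ge1$ and $z_a=(z^2+a^2)^{1/2}$ for $a\ge0$. The odd and even extensions of $f$ across $z=0$ are denoted by $f^o$ and~$f^e$. For a kernel $H$ that is even in $z$, let
\[
 K_Hf(X)=(H*f^o)(X)=\int_\Omega\bigl(H(X-Y)-H(X-\bar Y)\bigr)f(Y)\,dY .
\]
For $\ep\in[0,1]$, put $G_\ep(X)=\beta^{-1}(|X|^2+\ep^2)^{-\beta/2}$ and $K=K_{G_\ep}$, and consider
\begin{equation}\label{eq}
 \theta_t+u\cdot\nabla\theta=0,\qquad u=(-\p_zK\theta,\p_xK\theta).
\end{equation}
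When $\ep=0$, this is \eqref{gsqg} after a rescaling of time. Positive values of $\ep$ serve as approximations.

The conormal derivatives are the commuting vector fields $Z_1=\p_x$ and $Z_2=z\p_z$. The spaces $H^k_\co$ and $W^{k,\infty}_\co$ are defined by the norms
\[
 \nn f_k=\sum_{|\gamma|\le k}\nn{Z^\gamma f}_{L^2(\Omega)},\qquad
 \nn f_{k,\infty}=\sum_{|\gamma|\le k}\nn{Z^\gamma f}_{L^\infty(\Omega)} .
\]
In terms of $Z=(Z_1,Z_2)$, the material derivative reads
\[
 D_t=\p_t+v\cdot Z,\qquad v=v^\ep[\theta]=\Bigl(u_1,\frac{u_2}z\Bigr)=\bigl(-\p_zK\theta,\ z^{-1}K\p_x\theta\bigr).
\]
We fix an integer
\begin{equation}\label{m}
 m>2+\frac1{1-\beta}.
\end{equation}
To measure the normal derivative, we introduce
\[
 \sigma=\frac z{z_\ep^{1+\beta}},\qquad \Sigma=1+|\theta|\sigma,\qquad
 [\theta]_\ep=\Bigl\Vert\frac{|\p_z\theta|+|z\p_z^2\theta|}{\Sigma}\Bigr\Vert_{L^\infty},\qquad
 \NN_\ep(\theta)=\nn\theta_m+\nn\theta_{2,\infty}+[\theta]_\ep .
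\]
Note that $\sigma\le z_\ep^{-\beta}\le z^{-\beta}$, with equality when $\ep=0$, and that $|Z_2\sigma|\lec\sigma$. Let $\XX^m$ be the set of functions with bounded support for which $\NN_0$ is finite. It contains every compactly supported function in $H^m(\Omega)$, and its elements are $C^{1-\beta}$ up to the boundary. It is not a vector space, because of the way $\theta$ enters \eqref{struct0}.

By a \emph{solution} on $[0,T]$, we mean a function $\theta\in L^\infty(0,T;W^{2,\infty}_\co)\cap C([0,T];L^2)$ that is supported in a fixed $\Omega_R$ and satisfies \eqref{eq} in the sense of distributions. Our first result is the local theory for $\ep=0$.

\begin{Theorem}[Local well-posedness]\label{T1}
Let $0<\alpha<1/2$, and let $\theta_0\in\XX^m$ be supported in $\Omega_{R_0}$. There exist $T>0$, depending only on $\alpha$, $m$, $R_0$, and an upper bound for $\NN_0(\theta_0)$, and a solution $\theta$ of \eqref{gsqg} on $[0,T]$ with $\theta(0)=\theta_0$ and
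\[
 \sup_{[0,T]}\NN_0(\theta(t))<\infty .
\]
Every solution $\theta'$ on $[0,T']$, where $T'\le T$, satisfies
\begin{equation}\label{stab}
 \sup_{[0,T']}\nn{\theta(t)-\theta'(t)}_{L^2}\le C\nn{\theta_0-\theta'(0)}_{L^2},
\end{equation}
where $C$ depends on the same quantities as $T$, on $\sup_t\nn{\theta'}_{2,\infty}$, and on the support of~$\theta'$. In particular, the solution is unique. If $\theta_0\in H^k_\co$ for some $k>m$, then $\theta\in L^\infty(0,T;H^k_\co)$.
\end{Theorem}

The range of $\alpha$ cannot be enlarged in this setting, since for $\alpha=1/2$ a smooth function with a nonzero trace has an unbounded velocity. We do not claim that \eqref{m} is optimal.

By iterating Theorem~\ref{T1}, we obtain a maximal interval $[0,T^*)$ on which $\NN_0(\theta(t))$ is locally bounded. The $L^1$ and $L^\infty$ norms of $\theta$ are conserved and bound the velocity, so the support grows at most linearly. Hence $\NN_0(\theta(t))\to\infty$ as $t\to T^*$ whenever $T^*<\infty$. The next theorem shows that this occurs, including for data in $C^\infty_c(\overline\Omega)$.

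\begin{Theorem}[Finite time singularity]\label{T2}
For every $0<\alpha<1/2$, there is $d\in(0,1)$ with the following property. Let $\theta_0\in\XX^m$ be odd in $x$, with $0\le\theta_0\le1$ for $x>0$ and $\theta_0=1$ on $[d,1/d]\times(0,1/d]$. Then the solution of \eqref{eq} with $\ep=0$ has $T^*\le2/\alpha$, and
\begin{equation}\label{lower}
 \nn{\p_x\theta(t)}_{L^\infty}\ge(1-\alpha t/2)^{-1/(2\alpha)},\qquad 0\le t<T^* .
\end{equation}
\end{Theorem}

We shall use the inequalities
\begin{align}
 \nn{Z^\gamma f}_{L^{2k/|\gamma|}}&\lec\nn f_{L^\infty}^{1-|\gamma|/k}\nn f_k^{|\gamma|/k},\qquad1\le|\gamma|\le k,\label{GN}\\
 \nn{Z^\gamma f\,Z^\kappa h}_{L^2}&\lec\nn f_{L^\infty}\nn h_k+\nn f_k\nn h_{L^\infty},\qquad|\gamma|+|\kappa|\le k,\label{prod}
\end{align}
for $f,h\in L^\infty\cap H^k_\co$; see~\cite{Gu}. We also need
\begin{equation}\label{L4}
 \nn{Zf}_{L^4}^2\lec\nn f_{L^2}\nn f_{2,\infty}
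\end{equation}
for $f\in W^{2,\infty}_\co$ with bounded support. Indeed, the adjoints of $Z_1$ and $Z_2$ are $-Z_1$ and $-(Z_2+1)$, so one integration by parts gives $\int(Z_if)^4\lec\nn f_{2,\infty}\int|f|(Z_if)^2$.

We call a kernel $H$ \emph{admissible} if it is even in $z$ and $|\p^\gamma H|\le C_\gamma(|X|+\ep)^{-\beta-|\gamma|}$ for all~$\gamma$. The kernels $Z_2^jG_\ep$ are admissible, with constants independent of~$\ep$.

\begin{Lemma}\label{L1}
Let $H$ be admissible, and let $f$ and $\theta$ be supported in $\Omega_R$.
\begin{enumerate}
\item[(i)] If $\mathcal K_H$ denotes either $\p_zK_H$ or $z^{-1}K_H$, then $Z_1\mathcal K_H=\mathcal K_HZ_1$ and $Z_2\mathcal K_H=\mathcal K_HZ_2+\mathcal K_{Z_2H}$.
\item[(ii)] We have $\nn{\mathcal K_Hf}_{L^q}\lec\nn f_{L^q}$ for $2\le q\le\infty$, and $\nn{\mathcal K_Hf}_{L^\infty}\lec\nn f_{L^q}$ for $q>2/(1-\beta)$.
\item[(iii)] For $k\ge1$, the vector $v=v^\ep[\theta]$ satisfies
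\[
 \nn{v_1}_k+\nn{v_2}_{k-1}\lec\nn\theta_k,\qquad
 \nn v_{1,\infty}\lec\nn\theta_{2,\infty},\qquad
 \nn v_{2,\infty}\lec\nn\theta_{2,\infty}+\nn\theta_m .
\]
\end{enumerate}
The constants are independent of $\ep$.
\end{Lemma}

\begin{proof}
Writing $z=(z-z')+z'$ and integrating by parts, we obtain
\begin{equation}\label{conv}
 Z_2(H*F)=H*Z_2F+(H+Z_2H)*F .
\end{equation}
This implies (i), since $Z_2\p_z=\p_z(Z_2-1)$ and $Z_2z^{-1}=z^{-1}(Z_2-1)$. For $\p_zK_H$, part (ii) is Young's inequality, because $|\nabla H|\lec|X|^{-1-\beta}$. The other case follows from Minkowski's inequality and
\begin{equation}\label{hardy}
 z^{-1}K_Hf(x,z)=\int_0^1(\p_zK_Hf)(x,sz)\,ds .
\end{equation}
The first two bounds in (iii) follow from (i) and (ii). For the third, we need the conormal derivatives of $\theta$ up to order three to lie in $L^q$ with $q>2/(1-\beta)$. Applying \eqref{GN} to the second derivatives of $\theta$, with $k=m-2$, gives this with $q=2(m-2)$, which is large enough by~\eqref{m}.
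\end{proof}

In the coordinates $(x,\log z)$, the trajectories of $u$ are those of $v$, and $Z$ is the usual gradient. By (iii), the trajectories of a solution are therefore unique and never reach the boundary, and $\theta$ is constant along them.

\begin{Lemma}\label{L2}
Let $\ep\in[0,1]$, and let $\theta$ be supported in $\Omega_R$ with $\NN_\ep(\theta)\le M$. Then the trace $\theta_b(x)=\theta(x,0)$ exists and is Lipschitz, and
\begin{equation}\label{trace}
 \Sigma\approx1+|\theta_b|\sigma\quad\text{in }\Omega,\qquad
 |\theta-\theta_b|\lec z+|\theta_b|z^{1-\beta}\quad\text{for }z\le R,
\end{equation}
with constants depending only on $\beta$, $M$, and $R$.
\end{Lemma}

\begin{proof}
We have $|\p_x\theta|\le M$ and $|\p_z\theta|\le M(1+|\theta|z^{-\beta})$, and $z^{-\beta}$ is locally integrable. So the trace exists and is Lipschitz. Gr\"onwall's inequality in $z$, applied in both directions, yields $|\theta|\lec|\theta_b|+z$ and $|\theta_b|\lec|\theta|+z$ for $z\le R$. Since $z\sigma\lec1$ there, the first claim holds for $z\le R$. For $z>R$, both of its sides are comparable to~$1$. The second claim follows by integrating the bound on $\p_z\theta$.
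\end{proof}

For $\ep>0$, the kernel is smooth and has bounded derivatives. Picard iteration for the flow map then gives a global solution of \eqref{eq} for any bounded $\theta_0$ with bounded support. Its velocity is smooth, and $u_2$ is odd in~$z$. Moreover, $\nn u_{L^\infty}\lec\nn{\theta_0}_{L^1\cap L^\infty}$ uniformly in~$\ep$. These solutions satisfy the following bounds.

\begin{Proposition}[A priori estimates]\label{PA}
Given $M_0$ and $R_0$, there is $T_0>0$ such that the following holds for all $\ep\in(0,1]$. If $\theta_0$ is supported in $\Omega_{R_0}$ and $\NN_\ep(\theta_0)\le M_0$, then the solution of \eqref{eq} satisfies
\[
 \sup_{[0,T_0]}\NN_\ep(\theta(t))\le2M_0+2,\qquad
 \sup_{[0,T_0]}\nn{\theta(t)}_k\le C_k\nn{\theta_0}_k\quad\text{for }k\ge m,
\]
where $C_k$ is independent of $\ep$.
\end{Proposition}

The proof has four parts. Proposition~\ref{PC} reduces the conormal estimates to a linear equation. Proposition~\ref{PS} describes the shear, and Proposition~\ref{PL} uses it to solve the linear equation without loss. Proposition~\ref{PU} provides the pointwise bounds.

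\section{A priori estimates}\label{sec3}

In this section, $\ep\in(0,1]$, and $\theta$ is a solution of \eqref{eq} on $[0,T]$, with $T\le1$, such that
\begin{equation}\label{boot}
 \NN_\ep(\theta(t))\le M\quad\text{and}\quad\theta(t)\text{ is supported in }\Omega_R,\qquad0\le t\le T .
\end{equation}
All constants depend only on $\beta$, $m$, $M$, and $R$, unless stated otherwise. In particular, $\nn v_{2,\infty}\lec1$. We write
\[
 g=\p_z\theta,\qquad S=\p_zu_1 .
\]
We also fix an even function $\chi_0\in C_c^\infty(-2,2)$ with $0\le\chi_0\le1$ that equals $1$ on $[-1,1]$, and set $\chi_1=1-\chi_0$.

\subsection{Conormal derivative estimates}
This step follows the scheme of~\cite{AK}.

\begin{Proposition}\label{PC}
Let $\theta_0\in H^k_\co$ and $1\le|\gamma|\le k$. Then $f=Z^\gamma\theta$ satisfies
\begin{equation}\label{lin}
 D_tf+g\,\p_xKf=h,
\end{equation}
where $\nn h_{L^2}\le C_k\nn\theta_k$.
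\end{Proposition}

\begin{proof}
The Leibniz rule gives
\[
 D_tf=-\sum_{0<\kappa<\gamma}\binom\gamma\kappa Z^\kappa v\cdot ZZ^{\gamma-\kappa}\theta-Z^\gamma v_1\,Z_1\theta-Z^\gamma v_2\,Z_2\theta .
\]
Each term in the sum has at least one derivative on $v$ and at least two on~$\theta$. We apply \eqref{prod}, with $k-2$ in place of $k$, to the pair $(Zv,Z^2\theta)$. By Lemma~\ref{L1}(iii), the $L^2$ norm of the sum is at most a constant times
\[
 \nn v_{1,\infty}\nn\theta_k+\nn v_{k-1}\nn\theta_{2,\infty}\le C_k\nn\theta_k .
\]
The same lemma bounds $Z^\gamma v_1Z_1\theta$. For the last term, Lemma~\ref{L1}(i) yields
\[
 Z^\gamma v_2=z^{-1}K\p_xf+\sum_{\kappa<\gamma}z^{-1}K_{H_\kappa}\p_xZ^\kappa\theta
\]
with admissible kernels $H_\kappa$. This sum is bounded in $L^2$ by $C_k\nn\theta_k$, and $Z_2\theta$ is bounded. The remaining product is $Z_2\theta\,z^{-1}K\p_xf=g\,\p_xKf$.
\end{proof}

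\subsection{Shear estimates}
We now make \eqref{shear0} precise.

\begin{Proposition}\label{PS}
Let $\delta=\frac12\min\{\beta,1-\beta\}$. There is $c_\beta>0$ such that, in $\Omega_R$,
\begin{equation}\label{shear}
 |S-c_\beta\theta\sigma|\lec\Sigma^{1-\delta/\beta},\qquad|S|+|Z_2S|\lec\Sigma .
\end{equation}
\end{Proposition}

\begin{proof}
The distribution $\p_z\theta^o$ is the sum of $g^e$ and a measure on $\{z=0\}$ with density $2\theta_b$. Hence $S=S_1+S_2$, where
\[
 S_1=2z\int_\RR\frac{\theta_b(x')\,dx'}{((x-x')^2+z_\ep^2)^{1+\beta/2}},\qquad S_2=-\p_zG_\ep*g^e .
\]
Replacing $\theta_b(x')$ with $\theta_b(x)$ in $S_1$ produces $c_\beta\theta_b(x)\sigma$. Since $\theta_b$ is Lipschitz, the error is $O(zz_\ep^{-\beta})=O(1)$. Applying $Z_2$ to the kernel of $S_1$ multiplies it by a bounded function. Thus
\begin{equation}\label{S1}
 |S_1-c_\beta\theta_b\sigma|\lec1,\qquad|Z_2S_1|\lec1+|\theta_b|\sigma .
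\end{equation}

By \eqref{conv}, we have $Z_2S_2=-\p_zG_\ep*(Z_2g)^e-\p_z(Z_2G_\ep)*g^e$. Every admissible $H$ satisfies
\[
 |\p_zH(X-Y)+\p_zH(X-\bar Y)|\lec\frac z{z_\ep}(|X-Y|+\ep)^{-1-\beta},\qquad X,Y\in\Omega .
\]
This is immediate for $z\ge\ep$. For $z<\ep$, it follows from the mean value theorem, because the left side vanishes at $z=0$. Next, \eqref{boot} and Lemma~\ref{L2} give
\[
 |g(Y)|+|Z_2g(Y)|\lec1+\bigl(|\theta_b(x)|+|x-x'|\bigr)(z'+\ep)^{-\beta},\qquad Y\in\Omega_R .
\]
The terms $1$ and $|x-x'|$ contribute $O(1)$ to the convolutions, since $|X-Y|^{-1-\beta}$ and $|x-x'|^{-\beta}(z')^{-\beta}$ are integrable over~$\Omega_R$. For the term $|\theta_b(x)|$, we use
\[
 \int_{\Omega_R}\frac{dY}{(|X-Y|+\ep)^{1+\beta}(z'+\ep)^\beta}
 \lec\int_0^R\frac{dz'}{(|z-z'|+\ep)^\beta(z'+\ep)^\beta}\lec z_\ep^{\delta-\beta}.
\]
The last step holds since the larger of $|z-z'|+\ep$ and $z'+\ep$ is at least $z_\ep/2$, while $\delta<\beta$ and $\beta+\delta<1$. We conclude that
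\begin{equation}\label{S2}
 |S_2|+|Z_2S_2|\lec1+|\theta_b|\sigma z_\ep^\delta .
\end{equation}
By \eqref{trace}, we also have $|\theta-\theta_b|\sigma\lec1+\Sigma z_\ep^\delta$. Finally, $\Sigma\lec z_\ep^{-\beta}$ in $\Omega_R$, so that $z_\ep^\delta\lec\Sigma^{-\delta/\beta}$. Together with \eqref{S1} and \eqref{S2}, this gives~\eqref{shear}.
\end{proof}

For $s,t\in[0,T]$, let $\Phi=(\Phi_1,\Phi_2)$ be the flow map of $u$ from time $s$ to time $t$, and let $\tau=|t-s|$. Since $v_2$ is bounded and $D_t\theta=0$, we have
\begin{equation}\label{comp}
 |D_t\Sigma|\lec\Sigma,\qquad\Sigma(t,\Phi(X))\approx\Sigma(s,X),\qquad\Phi_2(X)\approx z .
\end{equation}
We set $\eta=Z_2\Phi_1$ and $\xi=Z_2\log\Phi_2$.

\begin{Lemma}\label{L3}
There are $T_1>0$ and $C_*>1$ such that, if $T\le T_1$, then $1/2\le\xi\le2$, and
\begin{equation}\label{twist}
 |\eta|\approx\tau z\Sigma(s,X),\qquad|Z_2\eta|\lec\tau z\Sigma(s,X)
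\end{equation}
whenever $\Sigma(s,X)\ge C_*$.
\end{Lemma}

\begin{proof}
In the coordinates $(x,\log z)$, the map $\Phi$ is the flow of a vector field with two bounded derivatives. Hence $\xi-1$, $\eta$, and $Z_2\xi$ are $O(\tau)$, which gives the bounds on~$\xi$. We have
\begin{equation}\label{eta}
 \p_t\eta=(Z_1v_1)\eta+(Z_2v_1)\xi,\qquad\eta|_{t=s}=0,
\end{equation}
with the coefficients evaluated along the trajectory, and $Z_2v_1=zS$. A trajectory with $\Sigma(s,X)\ge C_*$ lies in the support of $\theta$, and $\theta$ is constant on it. If $C_*$ is large, then \eqref{shear} and \eqref{comp} show that on the whole trajectory $S$ has the sign of $\theta$ and $|S|\approx\Sigma(s,X)$. So the forcing in \eqref{eta} has one sign, and the first estimate follows. Applying $Z_2$ to \eqref{eta}, we obtain
\[
 \p_tZ_2\eta=(Z_1v_1)Z_2\eta+(Z_1^2v_1)\eta^2+2(Z_1Z_2v_1)\eta\xi+(Z_2^2v_1)\xi^2+(Z_2v_1)Z_2\xi .
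\]
Since $Z_2^2v_1=z(S+Z_2S)$, each of the last four terms is $O(z\Sigma(s,X))$. This gives the second estimate.
\end{proof}

\subsection{Estimates for the linearized equation}
The following proposition is the core of the paper.

\begin{Proposition}\label{PL}
There is $T_2\in(0,T_1]$ such that, if $T\le T_2$, then every $f\in C([0,T];L^2)$ that solves \eqref{lin} with $h\in L^1(0,T;L^2)$ satisfies
\begin{equation}\label{linest}
 \nn{f(t)}_{L^2}\le2\nn{f(0)}_{L^2}+2\int_0^t\nn{h(s)}_{L^2}\,ds,\qquad0\le t\le T .
\end{equation}
\end{Proposition}

We first prove a smoothing estimate for the transport propagator $\UU(t,s)f=f\circ\Phi^{-1}$, which is unitary on $L^2(\Omega)$. For a length $r\in[\ep,1]$, put
\[
 \varphi_r=\frac z{z_r},\qquad W=(\Sigma\varphi_r)^{1/2}.
\]
Since $r\ge\ep$ and $\sigma\le z^{-\beta}$, we have
\begin{equation}\label{weights}
 \varphi_rz_r^{-\beta}\le\sigma,\qquad\sigma\varphi_r\le z_r^{-\beta},\qquad W^2\lec r^{-\beta}.
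\end{equation}
We call $w(t,X)$ an \emph{$r$-weight} if it is locally Lipschitz in $X\in\Omega$ and
\begin{equation}\label{rw}
 |w|+|Z_2w|\lec W,\qquad r|\p_xw|W\lec1 .
\end{equation}
Below, $|rD_x|$ and $\langle rD\rangle=(1-r^2\Delta)^{1/2}$ are Fourier multipliers on $\RR^2$. Functions on $\Omega$ are extended by zero before these are applied.

\begin{Lemma}\label{L4s}
Let $T\le T_1$ and $p=2/\beta$. If $w$ is an $r$-weight and $A(t)=|rD_x|^{1/2}\langle rD\rangle^{-1}w(t)$, then
\begin{equation}\label{smooth}
 \nn{A(t)\UU(t,0)f}_{L^p(0,T;L^2(\RR^2))}^2\lec r^{-\beta(1-\beta)}\nn f_{L^2}^2 .
\end{equation}
\end{Lemma}

\begin{proof}
For $\phi,\psi\in C_c^\infty(\RR^2)$ and $s\ne t$, consider
\[
 I=\int_\Omega\bigl(w(t)\,r\p_x\phi\bigr)\circ\Phi\;\,w(s)\psi\,dX .
\]
We claim that
\begin{equation}\label{mix}
 |I|\lec\min\{r^{-\beta},\tau^{-1}\}\,\nn{\langle rD\rangle\phi}_{L^2}\nn{\langle rD\rangle\psi}_{L^2}.
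\end{equation}
The bound by $r^{-\beta}$ follows from \eqref{weights}. For the other one, let $\chi=\chi_1(\theta(s)\sigma/C_*)$. Its support is a compact subset of $\Omega$ on which $\Sigma(s)\ge C_*$. Also $|Z_2\chi|\lec1$, because $|Z_2(\theta\sigma)|\lec\Sigma$ and $\Sigma\lec1$ where $\chi_1'\ne0$.

We insert $1=(1-\chi)+\chi$ in $I$. On the support of $1-\chi$, both $w(s)$ and $w(t)\circ\Phi$ are bounded, by \eqref{comp}. So this part is $O(\nn{r\p_x\phi}_{L^2}\nn\psi_{L^2})$. In the other part, we write $w(t)\p_x\phi=\p_xF-\phi\,\p_xw(t)$ with $F=w(t)\phi$. By \eqref{rw} and \eqref{comp}, the term with $\p_xw(t)$ is $O(\nn\phi_{L^2}\nn\psi_{L^2})$. It remains to bound
\[
 I_0=r\int_\Omega(\p_xF)\circ\Phi\;E\,dX,\qquad E=\chi w(s)\psi .
\]
The chain rule reads $Z_2(F\circ\Phi)=\eta\,(\p_xF)\circ\Phi+\xi\,(Z_2F)\circ\Phi$. We solve for $(\p_xF)\circ\Phi$ and integrate by parts, obtaining
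\[
 I_0=-r\int_\Omega F\circ\Phi\;(Z_2+1)\Bigl(\frac E\eta\Bigr)dX-r\int_\Omega\frac\xi\eta\,(Z_2F)\circ\Phi\;E\,dX .
\]
By \eqref{twist}, \eqref{rw}, and \eqref{comp}, it follows that
\[
 |I_0|\lec\frac r\tau\int_\Omega\frac{W^2}{z\Sigma}\Bigl(|\phi|\circ\Phi\,\bigl(|\psi|+|Z_2\psi|\bigr)+|Z_2\phi|\circ\Phi\,|\psi|\Bigr)dX .
\]
Here $W^2/(z\Sigma)=1/z_r\le\min\{1/r,1/z\}$. Since $\Phi$ preserves measure and $\Phi_2\approx z$, the Cauchy--Schwarz inequality completes the proof of \eqref{mix}.

Let $\mathcal W(t,s)=\langle rD\rangle^{-1}w(t)\UU(t,s)w(s)\langle rD\rangle^{-1}$. By \eqref{mix}, the operator $|rD_x|\mathcal W(t,s)$ has norm $O(\min\{r^{-\beta},\tau^{-1}\})$ on $L^2(\RR^2)$. Since $\mathcal W(t,s)^*=\mathcal W(s,t)$, the same is true of $\mathcal W(t,s)|rD_x|$. The three lines theorem then gives
\[
 \nn{A(t)\UU(t,s)A(s)^*}=\bigl\Vert|rD_x|^{1/2}\mathcal W(t,s)|rD_x|^{1/2}\bigr\Vert\lec\min\{r^{-\beta},|t-s|^{-1}\}.
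\]
The $L^{p/2}(\RR)$ norm of $\min\{r^{-\beta},|t|^{-1}\}$ is $Cr^{-\beta(1-\beta)}$. By Young's inequality, this bounds the operator with kernel $A(t)\UU(t,s)A(s)^*$ from $L^{p'}_tL^2$ to $L^p_tL^2$. That operator is the product of the map in \eqref{smooth} with its adjoint, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PL}]
We write $g\,\p_xK$ as a bounded operator plus a sum of products of the operators from Lemma~\ref{L4s}.

\emph{Step 1: Decomposition.} Using a radial dyadic partition of unity, we write $G_\ep=\sum_rH_r$, with $r=2^j\ep$ and $j\ge0$. Here $H_r$ is radial and supported in $\{|X|\le2r\}$, and $|\p^\gamma H_r|\lec r^{-\beta-|\gamma|}$. The kernel
\[
 k_r(X,Y)=H_r(X-Y)-H_r(X-\bar Y)
\]
of $K_r=K_{H_r}$ is odd in both $z$ and $z'$. On $\Omega\times\Omega$, it is supported where $|X-Y|\le2r$, and $|\p_xk_r|\lec\varphi_r(z)r^{-1-\beta}$.

For $r>1$, we have $|g\,\p_xk_r|\lec r^{-2-\beta}$, since $zg$ is bounded. As $g$ is supported in $\Omega_R$, the Hilbert--Schmidt norm of $g\,\p_xK_r$ is $O(r^{-1-\beta})$, which is summable. From now on, $r\le1$.

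Let $g_\sharp=g\chi_1(\theta_b\sigma)$. Using \eqref{trace}, $\p_xg=z^{-1}Z_1Z_2\theta$, and $\sigma\lec1/z$ in $\Omega_R$, we get
\begin{equation}\label{gs}
 |g-g_\sharp|\lec1,\qquad|g_\sharp|+|Z_2g_\sharp|\lec|\theta_b|\sigma,\qquad|\p_xg_\sharp|\lec1/z .
\end{equation}
Let $q=q(t,x)=(\theta_b^2+r^{2\beta})^{1/4}$. Then $q^2$ is Lipschitz in $x$, and thus
\begin{equation}\label{q}
 |\theta_b|\le q^2,\qquad|\p_xq|\lec\frac1q,\qquad|q(x)-q(x')|\lec\frac{|x-x'|}{q(x)},\qquad W\lec qr^{-\beta/2},
\end{equation}
where the last bound uses \eqref{trace} and \eqref{weights}. We split
\begin{equation}\label{split}
 g\,\p_xK_r=(g-g_\sharp)\p_xK_r+\frac{g_\sharp}q\,[q,\p_xK_r]+\frac{g_\sharp}q\,\p_xK_r\,q .
\end{equation}
By Schur's test, the first operator on the right has norm $O(r^{1-\beta})$. The kernel of the second is bounded by $C\sigma r\cdot\varphi_rr^{-1-\beta}\lec r^{-2\beta}$, so its norm is $O(r^{2-2\beta})$. Both bounds are summable over dyadic $r\le1$.

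\emph{Step 2: Factorization.} The last operator in \eqref{split} equals $w_1\p_xN_rw_2$, where
\[
 w_1=g_\sharp q^{-1}\varphi_rz_r^{\beta/2},\qquad w_2=q\varphi_rz_r^{-\beta/2},
\]
and $N_r$ is the operator on $L^2(\RR^2)$ with kernel
\[
 n_r(X,Y)=z_r^{1-\beta/2}\,\frac{k_r(X,Y)}{zz'}\,(z'_r)^{1+\beta/2}.
\]
We check that $w_1$ and $w_2$ are $r$-weights. By \eqref{trace} and \eqref{weights}--\eqref{q}, we have
\begin{align*}
 |w_1|^2+|Z_2w_1|^2&\lec(|\theta_b|\sigma\varphi_r)(\sigma\varphi_rz_r^\beta)\lec W^2,\\
 |w_2|^2+|Z_2w_2|^2&\lec\varphi_r(|\theta_b|+r^\beta)\varphi_rz_r^{-\beta}\lec\varphi_r(|\theta_b|\sigma+1)\lec W^2 .
\end{align*}
Moreover, $|\p_xw_1|\lec q^{-1}z_r^{\beta/2-1}$ and $|\p_xw_2|\lec q^{-1}r^{-\beta/2}$. Together with $W\lec qr^{-\beta/2}$, these give the second condition in \eqref{rw}.

The kernel $n_r$ is supported where $|x-x'|\le2r$ and $\bigl||z|-|z'|\bigr|\le2r$. On this set, $z_r\approx z'_r$. It is smooth and satisfies $|\p^\gamma n_r|\lec r^{-\beta-|\gamma|}$. This is clear for $|z|\ge4r$. For $|z|\le4r$, it follows from the oddness of $k_r$, which gives
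\[
 \frac{k_r(X,Y)}{zz'}=\int_0^1\!\!\int_0^1(\p_z\p_{z'}k_r)\bigl((x,sz),(x',s'z')\bigr)\,ds\,ds' .
\]
Schur's test, applied to $n_r$ and its derivatives of order at most one in each of $X$ and $Y$, shows that $\nn{\langle rD\rangle N_r\langle rD\rangle}\lec r^{2-\beta}$. Since $N_r$ commutes with translations in $x$, we obtain
\[
 w_1\p_xN_rw_2=B_r^*O_rA_r,\qquad O_r=ir^{-1}\operatorname{sgn}(D_x)\langle rD\rangle N_r\langle rD\rangle,\qquad\nn{O_r}\lec r^{1-\beta},
\]
where $B_r$ and $A_r$ are the operators from Lemma~\ref{L4s} with the weights $w_1$ and $w_2$, respectively.

Let $\mathcal H$ be the direct sum of copies of $L^2(\RR^2)$ over the finitely many $r=2^j\ep\le1$. Define $\mathbf A=(r^{(1-\beta)/2}A_r)_r$, $\mathbf B=(r^{(1-\beta)/2}B_r)_r$, and $\mathbf O=\bigoplus_rr^{\beta-1}O_r$. We have shown that
\begin{equation}\label{fact}
 g\,\p_xK=\mathcal R+\mathbf B^*\mathbf O\mathbf A,\qquad\nn{\mathcal R}+\nn{\mathbf O}\lec1 .
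\end{equation}
Since $p>2$, Minkowski's inequality and \eqref{smooth} give
\begin{equation}\label{AB}
 \nn{\mathbf A(t)\UU(t,0)f}_{L^p_t\mathcal H}^2+\nn{\mathbf B(t)\UU(t,0)f}_{L^p_t\mathcal H}^2
 \lec\sum_{r\le1}r^{(1-\beta)^2}\nn f_{L^2}^2\lec\nn f_{L^2}^2 .
\end{equation}

\emph{Step 3: Duhamel's formula.} By \eqref{AB} and duality, the operator
\[
 F\mapsto\int_0^T\mathbf A(t)\UU(t,s)\mathbf B(s)^*F(s)\,ds
\]
is bounded from $L^{p'}_t\mathcal H$ to $L^p_t\mathcal H$. The Christ--Kiselev lemma states that, for an integral operator between Banach-valued spaces $L^{p'}$ and $L^p$ with $p'<p$, restricting the integral to $s<t$ increases the norm by at most a factor depending on~$p$; see \cite{CK,SS}. So the same bound holds with $\int_0^t$ in place of~$\int_0^T$. By \eqref{fact}, we have
\[
 f(t)=\UU(t,0)f(0)+\int_0^t\UU(t,s)\bigl(h-\mathcal Rf-\mathbf B^*\mathbf O\mathbf Af\bigr)(s)\,ds .
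\]
Set $a=\nn{\mathbf Af}_{L^p_t\mathcal H}$, $n=\nn f_{L^\infty_tL^2}$, and $n_0=\nn{f(0)}_{L^2}+\nn h_{L^1_tL^2}$. Note that $a<\infty$, since $\mathbf A$ has finitely many components. H\"older's inequality gives $\nn{\mathbf Af}_{L^{p'}_t\mathcal H}\le T^{1-\beta}a$. Therefore,
\[
 a\le C(n_0+Tn+T^{1-\beta}a),\qquad n\le n_0+C(Tn+T^{1-\beta}a).
\]
For $T$ small, these imply $n\le2n_0$. The same argument on $[0,t]$ gives \eqref{linest}.
\end{proof}

\subsection{Uniform bounds}
It remains to estimate the two pointwise quantities in $\NN_\ep$.

\begin{Proposition}\label{PU}
For $0\le t\le T$, we have
\[
 \nn{\theta(t)}_{2,\infty}+[\theta(t)]_\ep\le\nn{\theta_0}_{2,\infty}+[\theta_0]_\ep+Ct .
\]
\end{Proposition}

\begin{proof}
For $|\gamma|\le2$, the Leibniz rule gives $|D_tZ^\gamma\theta|\lec\nn v_{2,\infty}\nn\theta_{2,\infty}\lec1$. Using $\p_zu_2=-Z_1v_1$ and $Z_2v_1=zS$, we compute
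\begin{align*}
 D_tg&=-SZ_1\theta+gZ_1v_1,\\
 D_tZ_2g&=-(Z_2S)Z_1\theta-2SZ_1Z_2\theta+(Z_1v_1-Z_2v_2)Z_2g+gZ_1Z_2v_1 .
\end{align*}
By \eqref{boot} and \eqref{shear}, both right sides are $O(\Sigma)$. In view of \eqref{comp}, the functions $D_t(g/\Sigma)$ and $D_t(Z_2g/\Sigma)$ are bounded. We conclude by integrating along trajectories.
\end{proof}

\subsection{Conclusion of the a priori estimates}
Let $\theta_0$ be as in Proposition~\ref{PA}. Since $u$ is bounded uniformly in $\ep$, there is $R=R(M_0,R_0)$ such that $\theta(t)$ is supported in $\Omega_R$ for $t\le1$. For fixed $\ep>0$, the functions $v$ and $S$ are smooth up to the boundary, and $\Sigma$ is bounded. The transport equations for $Z^\gamma\theta$, $g$, and $Z_2g$ then show that $\NN_\ep(\theta(t))$ is finite and continuous in~$t$.

Put $M=2M_0+2$, and suppose that \eqref{boot} holds with $T\le T_2$. Propositions~\ref{PC} and~\ref{PL}, together with conservation of the $L^2$ norm, give
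\begin{equation}\label{tame}
 \nn{\theta(t)}_k\le2\nn{\theta_0}_k+C_k\int_0^t\nn{\theta(s)}_k\,ds .
\end{equation}
Adding \eqref{tame} with $k=m$ to Proposition~\ref{PU}, we obtain $\NN_\ep(\theta(t))\le2M_0+Ct$. By continuity, \eqref{boot} holds up to $T_0=\min\{1,T_2,1/C\}$. The bound on $\nn\theta_k$ follows from \eqref{tame} and Gr\"onwall's inequality. This proves Proposition~\ref{PA}.

\section{Proof of Theorem~\ref{T1}}\label{sec4}

The condition $[\theta_0]_\ep<\infty$ requires a bounded normal derivative, so we first flatten the data near the boundary. For small $\ep>0$, let
\[
 \theta_0^\ep=\chi_1(z/\ep)\,\theta_0+\chi_0(z/\ep)\,\bar\theta(x),\qquad
 \bar\theta(x)=\frac1\ep\int_\ep^{2\ep}\theta_0(x,z)\,dz .
\]
The conormal derivatives of $\chi_0(z/\ep)$ are bounded uniformly in $\ep$, and $\ep\nn{\p_x^j\bar\theta}_{L^2(\RR)}^2\le\nn{\p_x^j\theta_0}_{L^2}^2$. Hence
\[
 \nn{\theta_0^\ep}_k\le C_k\nn{\theta_0}_k,\qquad\nn{\theta_0^\ep}_{2,\infty}\lec\nn{\theta_0}_{2,\infty},\qquad\theta_0^\ep\to\theta_0\text{ in }L^2 .
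\]
Let $\theta_b$ be the trace of $\theta_0$. By Lemma~\ref{L2} with $\ep=0$, both $\theta_0$ and $\bar\theta$ differ from $\theta_b$ by $O(\ep+|\theta_b|\ep^{1-\beta})$ when $\ep\le z\le2\ep$. Since $\sigma\approx z^{-\beta}$ for $z\ge\ep$, it follows that, for $\ep$ small,
\[
 |\p_z\theta_0^\ep|+|z\p_z^2\theta_0^\ep|\lec1+|\theta_b|z^{-\beta}\lec1+|\theta_0^\ep|\sigma,\qquad z\ge\ep .
\]
The left side vanishes for $z<\ep$. Thus $\NN_\ep(\theta_0^\ep)\le M_0$, where $M_0$ depends only on $\beta$, $m$, $R_0$, and a bound for $\NN_0(\theta_0)$. By Proposition~\ref{PA}, the solutions $\theta^\ep$ of \eqref{eq} with these data satisfy \eqref{boot} on a common interval $[0,T_0]$, and $T_0\le T_2$.

Next, we compare $\theta^\ep$ with an arbitrary solution $\theta'$ of \eqref{eq} with a parameter $\ep'\in[0,1]$, defined on $[0,T']\subset[0,T_0]$. Constants may now depend on $\sup_t\nn{\theta'}_{2,\infty}$ and on the support of $\theta'$. The difference $f=\theta'-\theta^\ep$ solves \eqref{lin}, with the coefficients of $\theta^\ep$ and
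\[
 h=-v_1^\ep[f]\,Z_1\theta'-v_2^\ep[f]\,Z_2f-\bigl(v^{\ep'}[\theta']-v^\ep[\theta']\bigr)\cdot Z\theta' .
\]
By Lemma~\ref{L1}(ii), the first term has $L^2$ norm $O(\nn f_{L^2})$. The same lemma and \eqref{L4} give
\[
 \nn{v_2^\ep[f]\,Z_2f}_{L^2}\lec\nn{Z_1f}_{L^4}\nn{Z_2f}_{L^4}\lec\nn f_{L^2}\nn f_{2,\infty}\lec\nn f_{L^2}.
\]
By scaling, $\nn{\nabla(G_\ep-G_0)}_{L^1(\RR^2)}=C\ep^{1-\beta}$. Together with \eqref{hardy}, this bounds the third term by $C(\ep+\ep')^{1-\beta}$. Proposition~\ref{PL} and Gr\"onwall's inequality now yield
\begin{equation}\label{diff}
 \sup_{[0,T']}\nn{\theta'-\theta^\ep}_{L^2}\lec\nn{\theta'(0)-\theta_0^\ep}_{L^2}+(\ep+\ep')^{1-\beta}.
\end{equation}

Choosing $\theta'=\theta^{\ep'}$ shows that $\theta^\ep$ converges in $C([0,T_0];L^2)$ to a function $\theta$ as $\ep\to0$. By interpolation with the uniform bounds, the convergence also holds in $C([0,T_0];H^1_\co)$ and locally uniformly in~$\Omega$. Lemma~\ref{L1}(ii) and the bound on $G_\ep-G_0$ give $v^\ep[\theta^\ep]\to v^0[\theta]$ in $L^2_{\rm loc}$, so $\theta$ solves \eqref{eq} with $\ep=0$. At every time, the bounds in $H^k_\co$ and $W^{2,\infty}_\co$ pass to the limit by weak lower semicontinuity. So does the inequality
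\[
 |\p_z\theta^\ep|+|z\p_z^2\theta^\ep|\le M(1+|\theta^\ep|z^{-\beta}),
\]
whose right side converges locally uniformly. Hence $\NN_0(\theta(t))$ is bounded on $[0,T_0]$, and higher conormal regularity persists. Finally, taking $\ep'=0$ in \eqref{diff} and letting $\ep\to0$ gives \eqref{stab}. The proof of Theorem~\ref{T1} is complete.

\section{Proof of Theorem~\ref{T2}}\label{sec5}

Here $\ep=0$, and constants depend only on~$\beta$. By uniqueness, $\theta$ remains odd in~$x$. The quadrant $Q=\{x>0,\ z>0\}$ is then invariant under the flow, and $0\le\theta\le1$ in~$Q$.

We begin with the velocity $u[f]$ of a function $f$ that is odd in~$x$. With $\tilde Y=(-x',z')$, we have
\begin{equation}\label{bs}
 u_1[f](X)=-\int_Q(k_1+k_2)(X,Y)f(Y)\,dY,\qquad u_2[f](x,z)=-u_1[f^T](z,x),
\end{equation}
where $f^T(x,z)=f(z,x)$ and
\[
 k_1=\frac{z'-z}{|X-Y|^{2+\beta}}-\frac{z'-z}{|X-\tilde Y|^{2+\beta}},\qquad
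 k_2=\frac{z'+z}{|X-\bar Y|^{2+\beta}}-\frac{z'+z}{|X+Y|^{2+\beta}} .
\]
Observe that $k_1(X,Y)=-k_1(Y,X)$ and $k_2\ge0$. In both kernels, the squares of the two distances differ by $4xx'$, and the larger distance is at least~$x'$. Thus
\begin{equation}\label{kb}
 |k_1|+k_2\lec\min\bigl\{|X-Y|^{-1-\beta},\ x|X-Y|^{-2-\beta}\bigr\}.
\end{equation}
It follows that \eqref{bs} defines $u[f]$ for every $f\in L^\infty(Q)$, with
\begin{equation}\label{ub}
 |u[f](X)|\lec|X|^{1-\beta}\nn f_{L^\infty}.
\end{equation}
Integrating first in $z'$ and then in $x'$, we find
\[
 \int_Qk_1\,dY=\int_Qk_2\,dY=P(x,z),\qquad P(x,z)=\frac{2x}\beta\int_0^1(a^2x^2+z^2)^{-\beta/2}\,da .
\]
Therefore $\bar u=u[1]=(-2P(x,z),2P(z,x))$. We have
\begin{equation}\label{P}
 P(x,z)\ge x\quad\text{for }|X|\le2,\qquad P(x,x)\ge1\quad\text{for }x\ge1,\qquad\bar u\cdot X\ge0\quad\text{for }z\ge x .
\end{equation}
The first bound follows from $P\ge(2/\beta)x|X|^{-\beta}$, and the second from the first by homogeneity. The third holds since $a^2z^2+x^2\le a^2x^2+z^2$ for $z\ge x$ and $0\le a\le1$.

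We now pass to self-similar variables. Let $\lambda=1/4$ and $L(t)=(1-\lambda\beta t)^{1/\beta}$ for $t<\min\{T^*,4/\beta\}$. Define the new time $s$ by $L=e^{-\lambda s}$, and set
\[
 \rho(s,X)=1-\theta(t,L(t)X),\qquad X\in Q .
\]
Then $0\le\rho\le1$, and
\[
 \p_s\rho+V\cdot\nabla\rho=0,\qquad V=u[1-\rho]+\lambda X=\bar u-u[\rho]+\lambda X,\qquad\operatorname{div}V=2\lambda .
\]
By \eqref{ub}, we may fix $R_*>2$ such that
\begin{equation}\label{far}
 V\cdot X\ge\frac\lambda2|X|^2\qquad\text{for }|X|\ge R_* .
\end{equation}
The barrier and the moment are
\[
 \mathcal D=\{X\in Q:x>1,\ z<x,\ |X|<R_*\},\qquad
 J(s)=\int_Q\rho\,x\,\omega\,dX,\qquad\omega=\min\{1,(|X|/2)^{-8}\}.
\]
For almost every $s$, we have
\begin{equation}\label{J}
 J'=\int_Q\rho\,\bigl(\omega u_1[1-\rho]+3\lambda x\omega+xV\cdot\nabla\omega\bigr)\,dX .
\end{equation}
Since $k_2\ge0$ and $\rho\le1$,
\[
 u_1[1-\rho]=-2P+\int_Q(k_1+k_2)\rho\,dY\le-P+\int_Qk_1\rho\,dY .
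\]
The antisymmetry of $k_1$ gives
\[
 \iint_{Q\times Q}\rho(X)\rho(Y)\omega(X)k_1\,dX\,dY=\iint_{|X|\le|Y|}\rho(X)\rho(Y)\bigl(\omega(X)-\omega(Y)\bigr)k_1\,dX\,dY,
\]
where the integrals converge absolutely by \eqref{kb}. For $|X|\le|Y|$, we have
\[
 0\le\omega(X)-\omega(Y)\lec\omega(X)\min\Bigl\{1,\frac{|X-Y|}{1+|X|}\Bigr\}.
\]
Using the second bound in \eqref{kb}, we deduce from \eqref{J} that
\begin{equation}\label{J2}
 J'\le\int_Q\rho\,\bigl(-\omega P+3\lambda x\omega+xV\cdot\nabla\omega\bigr)\,dX+C_0\nn e_{L^\infty(Q)}J,
\end{equation}
where
\[
 e(X)=\int_Q\min\Bigl\{1,\frac{|X-Y|}{1+|X|}\Bigr\}\frac{\rho(Y)}{|X-Y|^{2+\beta}}\,dY\lec(1+|X|)^{-\beta}.
\]

Consider any sequence of functions $0\le\rho\le1$ along which $J\to0$. Then $\rho\to0$ in $L^q$ on bounded subsets of $Q$, for every $q<\infty$. For $X$ in a bounded set, the kernels defining $u[\rho]$ and $e$ are bounded by $C|X-Y|^{-1-\beta}$ near $X$ and by $C|X-Y|^{-2-\beta}$ at infinity. Hence $u[\rho]$ and $e$ tend to zero uniformly on bounded sets. For $e$, the convergence is uniform on $Q$, by the decay in the last display. So there is $J_*>0$ such that $J\le J_*$ implies
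\begin{equation}\label{small}
 |u[\rho]|\le\lambda\quad\text{for }|X|\le R_*,\qquad C_0\nn e_{L^\infty(Q)}\le\lambda .
\end{equation}
We choose $d$ so small that the assumptions on $\theta_0$ give $\rho(0)=0$ in $\mathcal D$ and $J(0)<J_*$.

Suppose that $J\le J_*$ on an interval $[0,s_0]$. Then $V$ points strictly out of $\mathcal D$ on the three sides of $\mathcal D$ that lie in~$Q$. On $|X|=R_*$, this is \eqref{far}. On the other two sides, \eqref{P} and \eqref{small} give
\[
 V_1\le-2+2\lambda<0\quad\text{on }x=1,\qquad V_2-V_1\ge4-2\lambda>0\quad\text{on }z=x .
\]
Trajectories do not reach $z=0$, so every backward trajectory that starts in $\mathcal D$ stays there. Hence $\rho=0$ in $\mathcal D$ on $[0,s_0]$.

We now estimate the integrand in \eqref{J2}. For $|X|<2$, we have $\omega=1$, and by \eqref{P} the expression in parentheses is at most $(-1+3\lambda)x=-\lambda x\omega$. If $|X|>2$ and $\rho(X)\ne0$, then $X\notin\mathcal D$, so either $|X|\ge R_*$ or $z\ge x$. In both cases, $V\cdot X\ge\lambda|X|^2/2$, by \eqref{far}, \eqref{P}, and \eqref{small}. Consequently,
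\[
 V\cdot\nabla\omega=-8\omega\,\frac{V\cdot X}{|X|^2}\le-4\lambda\omega,
\]
and the expression in parentheses is again at most $-\lambda x\omega$. Thus \eqref{J2} and \eqref{small} give $J'\le0$ on $[0,s_0]$, so that $J(s_0)\le J(0)<J_*$. By continuity, $J<J_*$ and $\rho=0$ in $\mathcal D$ for as long as $\rho$ is defined.

We have proved that $\theta(t)=1$ in $L(t)\mathcal D$ for all $t<\min\{T^*,4/\beta\}$. Since $\theta$ vanishes on $x=0$, it follows that $\nn{\p_x\theta(t)}_{L^\infty}\ge1/L(t)$, which is \eqref{lower}. The right side tends to infinity as $t\to4/\beta$. Therefore $T^*\le4/\beta=2/\alpha$, and Theorem~\ref{T2} is proved.

\begin{thebibliography}{CCCGW}

\bibitem[AK]{AK} M.S.~Ayd{\i}n and I.~Kukavica, \emph{Euler equations in Sobolev conormal spaces}, arXiv preprint, July 2024.

\bibitem[BC]{BC} H.~Bahouri and J.-Y.~Chemin, \emph{\'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch. Rational Mech. Anal. \textbf{127} (1994).

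\bibitem[CCCGW]{CCCGW} D.~Chae, P.~Constantin, D.~C\'ordoba, F.~Gancedo, and J.~Wu, \emph{Generalized surface quasi-geostrophic equations with singular velocities}, Comm. Pure Appl. Math. \textbf{65} (2012).

\bibitem[CK]{CK} M.~Christ and A.~Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001).

\bibitem[CMT]{CMT} P.~Constantin, A.J.~Majda, and E.~Tabak, \emph{Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar}, Nonlinearity \textbf{7} (1994).

\bibitem[CN]{CN} P.~Constantin and H.Q.~Nguyen, \emph{Local and global strong solutions for SQG in bounded domains}, Phys. D \textbf{376/377} (2018).

\bibitem[GP]{GP} F.~Gancedo and N.~Patel, \emph{On the local existence and blow-up for generalized SQG patches}, Ann. PDE \textbf{7} (2021).

\bibitem[Gu]{Gu} O.~Gu\`es, \emph{Probl\`eme mixte hyperbolique quasi-lin\'eaire caract\'eristique}, Comm. Partial Differential Equations \textbf{15} (1990).

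\bibitem[HQSW]{HQSW} T.Y.~Hou, X.~Qin, Y.~Sire, and Y.~Wu, \emph{Self-similar blow-up profile for the one-dimensional reduction of generalized SQG with infinite energy}, arXiv:2603.11301.

\bibitem[ISG]{ISG} D.~Iftimie, T.C.~Sideris, and P.~Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations \textbf{24} (1999).

\bibitem[JKY]{JKY} I.-J.~Jeong, J.~Kim, and Y.~Yao, \emph{On well-posedness of $\alpha$-SQG equations in the half-plane}, Trans. Amer. Math. Soc. \textbf{378} (2025).

\bibitem[K]{K} T.~Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966).

\bibitem[KRYZ]{KRYZ} A.~Kiselev, L.~Ryzhik, Y.~Yao, and A.~Zlato\v s, \emph{Finite time singularity for the modified SQG patch equation}, Ann. of Math. (2) \textbf{184} (2016).

\bibitem[KYZ]{KYZ} A.~Kiselev, Y.~Yao, and A.~Zlato\v s, \emph{Local regularity for the modified SQG patch equation}, Comm. Pure Appl. Math. \textbf{70} (2017).

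\bibitem[MR]{MR} N.~Masmoudi and F.~Rousset, \emph{Uniform regularity for the Navier--Stokes equation with Navier boundary condition}, Arch. Ration. Mech. Anal. \textbf{203} (2012).

\bibitem[MTXX]{MTXX} Q.~Miao, C.~Tan, L.~Xue, and Z.~Xue, \emph{Local regularity and finite-time singularity for a class of generalized SQG patches on the half-plane}, arXiv:2410.19273.

\bibitem[RS]{RS} I.~Rodnianski and W.~Schlag, \emph{Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. \textbf{155} (2004).

\bibitem[SS]{SS} H.F.~Smith and C.D.~Sogge, \emph{Global Strichartz estimates for nontrapping perturbations of the Laplacian}, Comm. Partial Differential Equations \textbf{25} (2000).

\bibitem[WZZ]{WZZ} D.~Wei, Z.~Zhang, and H.~Zhu, \emph{Linear inviscid damping for the $\beta$-plane equation}, Comm. Math. Phys. \textbf{375} (2020).

\bibitem[Z]{Z} A.~Zlato\v s, \emph{Local regularity and finite time singularity for the generalized SQG equation on the half-plane}, arXiv:2305.02427.

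\end{thebibliography}

\end{document}
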